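\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}

\title[Superdiffusivity of directed polymers]{Superdiffusivity of lattice
directed polymers at strong disorder in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the directed polymer on $\Z^d$, $d\ge1$, in an i.i.d.\ environment
with finite exponential moments. We prove that its wandering exponent $\xi$ is
strictly larger than $1/2$ in almost every direction in which the quenched and
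annealed free energies differ. Nothing is assumed about the curvature of the
shape function or the existence of exponents. In dimension one we get
$\xi\ge3/5$ at every temperature. For last passage percolation with atomless
weights we get $\xi\ge1/2+\kappa_d$, where $\kappa_d>0$ depends only on $d$.
Both bounds hold in almost every direction.
\end{abstract}

\maketitle

{\footnotesize
\noindent{\bf Key words and phrases.} Directed polymers, strong disorder,
superdiffusivity, wandering exponent, last passage percolation.

\noindent{\bf MSC 2020 subject classifications.} Primary 60K35; secondary
60K37, 82B44.\par}

\section{Introduction}

Denote by $P$ the law of the simple random walk $\omega=(\omega_t)_{t\ge0}$ on
$\Z^d$ with $\omega_0=0$, and by $L_n$ the set of possible values of
$\omega_n$. Under another probability $Q$, the variables $\eta(t,y)$, $t\ge1$,
$y\in\Z^d$, are i.i.d.\ and non-constant, and
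$\lambda(\beta)=\ln Q[e^{\beta\eta(t,y)}]$ is finite for all $\beta\in\R$. Put
$H_n(\omega)=\sum_{t=1}^n\eta(t,\omega_t)$. For $\beta>0$ and $x\in L_n$, the
polymer with endpoint $x$ has partition function and law
\[
Z_n(x)=P[e^{\beta H_n}1_{\omega_n=x}],\qquad
\mu_{n,x}(d\omega)=\frac{e^{\beta H_n(\omega)}1_{\omega_n=x}}{Z_n(x)}\,P(d\omega).
\]
A \emph{direction} is a point $v\in\R^d$ with $|v|_1<1$. We write $[nv]$ for
the point of $L_n$ closest to $nv$, with ties broken lexicographically. The
limits
\[
g(v)=\lim_{n\to\infty}\frac1nQ\ln Z_n([nv]),\qquad
p(\beta,v)=\lim_{n\to\infty}\frac1nQ\ln\frac{Z_n([nv])}{QZ_n([nv])}\le0
\]
exist and are continuous in $v$ (cf.\ \cite{Co,RS}). We speak of \emph{strong
disorder in direction $v$} when $p(\beta,v)<0$.

The number $p(\beta,0)$ is the usual free energy of the polymer with a free
endpoint. It is negative exactly when $\beta$ exceeds a critical value
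$\beta_c$ \cite{CY}. Comets and Vargas \cite{CV} proved that $\beta_c=0$ for
$d=1$, and Lacoin \cite{La10} proved it for $d=2$. For $\beta>\beta_c$, strong
disorder thus holds in an open set of directions containing $0$. The standard
fractional moment bound shows that it holds in all directions when
$\beta\lambda'(\beta)-\lambda(\beta)>\ln(2d)$.

For $\beta\le\beta_c$ the polymer is diffusive, by the work of Comets and
Yoshida \cite{CY} and of Junk and Lacoin \cite{JL1,JL2}. A central conjecture of
the subject is that strong disorder makes it superdiffusive. To state this,
introduce the event
\[
T_n(v,\zeta)=\Big\{\max_{t\le n}|\omega_t-tv|\le n^\zeta\Big\}
\]
and the wandering and fluctuation exponents
\begin{align*}
\xi(v)&=\inf\Big\{\zeta>0:\ \lim_{n\to\infty}
Q\big[\mu_{n,[nv]}(T_n(v,\zeta))\big]=1\Big\},\\
\chi(v)&=\limsup_{n\to\infty}
\frac{\ln\big(1+Q|\ln Z_n([nv])-ng(v)|\big)}{\ln n}.
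\end{align*}
We prove the conjecture in almost every direction.

\begin{theorem}\label{th:main}
Let $d\ge1$ and $\beta>0$. For Lebesgue almost every direction $v$ such that
$p(\beta,v)<0$,
\[
\xi(v)\ \ge\ \frac{1+\chi(v)}2\ >\ \frac12 .
\]
More precisely, for every $\zeta<(1+\chi(v))/2$,
\begin{equation}\label{eq:exit}
\liminf_{n\to\infty}Q\big[\mu_{n,[nv]}(T_n(v,\zeta))\big]=0.
\end{equation}
\end{theorem}

In dimension one the bound can be made explicit.

\begin{theorem}\label{th:one}
Let $d=1$ and $\beta>0$. Then $\xi(v)\ge3/5$ for almost every direction $v$.
\end{theorem}

The method also covers zero temperature, that is, last passage percolation.
There $\ln Z_n(x)$ is replaced by the maximum of $H_n$ over the paths ending at
$x$, and $\mu_{n,x}$ by the Dirac mass at the maximizer.

\begin{theorem}\label{th:lpp}
For each $d\ge1$ there is $\kappa_d>0$ such that, at zero temperature and for
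every atomless law of the environment as above, $\xi(v)\ge\frac12+\kappa_d$ for
almost every direction $v$.
\end{theorem}

For $d=1$, superdiffusivity has been established in exactly solvable models
\cite{Jo,Se}, where $\xi=2/3$, and in models with a continuous symmetry, such as
the Gaussian one for which Petermann \cite{Pe} obtained $\xi\ge3/5$. Lacoin
\cite{La11} proved it in any dimension for environments with slowly decaying
correlations. On the lattice, Licea, Newman and Piza \cite{LNP} obtained $3/5$
in planar first passage percolation, but for a modified exponent. We know of no
published proof of $\xi>1/2$ for a general i.i.d.\ lattice environment in any
dimension, nor for any particular such environment when $d\ge2$.

Theorem \ref{th:main} consists of two inequalities. The first is one half of the
KPZ relation $\chi=2\xi-1$. That relation was derived by Chatterjee \cite{Ch}
and by Auffinger and Damron \cite{AD1,AD2} under the unproved hypothesis that the
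exponents exist in a strong sense. We borrow two ideas from them: to cut a
confined path into independent blocks, and to compare parallel tubes reached by
short connections. We remove the hypothesis by centering at $ng(v)$, by using
polynomially many tubes, and by choosing $v$ through the theorems of Lebesgue and
Alexandrov. This is done in sections \ref{s:prel} and \ref{s:tubes}.

The second inequality is $\chi(v)>0$. The logarithmic lower bounds of
\cite{BC,Pi}, which concern $d=1$, are not enough here, so we prove it in section
\ref{s:fluct}. The argument compares entropies at successive scales, a device
used for random walks in \cite{BDKY}. It was also guided by the way in which
\cite{JL1} exploits the many possible times of a favorable event along the path.

Two limitations should be noted. We cannot decide whether a prescribed direction
belongs to the exceptional null set, so the case $v=0$, and with it the driftless
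polymer with a free endpoint, remains open. Also, \eqref{eq:exit} is a statement
along a subsequence of lengths, which is what the definition of $\xi$ requires.

\section{Notations and preliminaries}\label{s:prel}

Unless otherwise stated, the constants $c,C>0$ may depend on $d$, $\beta$, $v$
and the law of $\eta$. We write $X_-=\max(-X,0)$. Note that $|[nv]-nv|\le d+1$.
We call $(\eta(t,y))_y$ the \emph{slice} $t$, and $\G_t$ is the $\sigma$-field of
the slices $1,\dots,t$. For $y-x\in L_{t-s}$, let
\[
Z_{s,t}(x,y)=P\Big[e^{\beta\sum_{j=1}^{t-s}\eta(s+j,x+\omega_j)}
1_{x+\omega_{t-s}=y}\Big].
\]
This variable has the law of $Z_{t-s}(y-x)$ and depends only on the slices in
$(s,t]$. For $r<s<t$,
\begin{equation}\label{eq:markov}
Z_{r,t}(x,z)=\sum_yZ_{r,s}(x,y)Z_{s,t}(y,z).
\end{equation}
Hence $a_n(x)=Q\ln Z_n(x)$ is superadditive in $(n,x)$. Clearly
$|a_n(x)|\le Cn$. We use the following standard facts \cite{Co,RS}. The function
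$g$ extends to a concave function on $\{|v|_1\le1\}$, we have
$a_n(x)\le ng(x/n)$ for all $x\in L_n$, and $a_n(x_n)/n\to g(v)$ whenever
$x_n/n\to v$ with $|v|_1<1$.

\subsection{A rate of convergence}

Let $W_n(x)=Z_n(x)/QZ_n(x)$. For $1\le t\le n$, let $\widetilde W_t$ be the
average of $W_n(x)$ over the slice $t$. Then
\begin{equation}\label{eq:slice}
W_n(x)=V_t\widetilde W_t,\qquad V_t=\sum_yf_t(y)w_y,\qquad
\mu_{n,x}(\omega_t=y)=\frac{f_t(y)w_y}{V_t},
\end{equation}
where $w_y=e^{\beta\eta(t,y)-\lambda(\beta)}$ and $f_t$ is a probability on $L_t$
which does not depend on the slice $t$. By Jensen's inequality,
\begin{equation}\label{eq:V}
Q\big[V_t^2+V_t^{-2}\mid\text{all slices but }t\big]\le C.
\end{equation}
The $t$-th martingale difference of $\ln Z_n(x)$ is
$X=Q[\ln V_t|\G_t]-Q[\ln V_t|\G_{t-1}]$, and \eqref{eq:V} gives
$Q[e^{|X|}|\G_{t-1}]\le C$. For $0\le\theta\le1/2$ we have
$e^{\theta X}\le1+\theta X+C\theta^2e^{|X|}$. We obtain, as in \cite{LW},
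\begin{equation}\label{eq:conc}
\mathrm{Var}(\ln Z_n(x))\le Cn,\qquad
Q[Z_n(x)^\theta]\le e^{\theta a_n(x)+C\theta^2n}.
\end{equation}

The next lemma combines the cascade bound of \cite{CV} with a crude form of
Alexander's convex hull argument \cite{Al}.

\begin{lemma}\label{lem:rate}
For every direction $v$, $\chi(v)\le2/3$.
\end{lemma}

\proof
Let $\hat a_m$ be the least concave majorant of $a_m$ on the convex hull of
$L_m$. By Jensen's inequality, \eqref{eq:markov}, the subadditivity of
$z\mapsto z^\theta$ and \eqref{eq:conc},
\begin{align*}
\theta a_{jm}(x)&\le\ln\sum_{y_1+\dots+y_j=x}\ \prod_{i=1}^jQ[Z_m(y_i)^\theta]\\
&\le j\big(\ln|L_m|+\theta\hat a_m(x/j)+C\theta^2m\big).
\end{align*}
Take $x=[jmv]$ and $\theta=m^{-1/2}$, and let $j\to\infty$. This gives
\[
\hat a_m(mv)\ge mg(v)-C\sqrt m\ln m.
\]
By Carath\'eodory's theorem, $(mv,\hat a_m(mv))$ is a convex combination
$\sum_i\alpha_i(y_i,a_m(y_i))$ of at most $d+2$ terms.

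Let $m=\lfloor n^{2/3}\rfloor$ and $j=\lfloor n/m\rfloor-A$, where $A$ is a
constant. For each $i$, concatenate $\lfloor\alpha_ij\rfloor$ blocks of length
$m$ and displacement $y_i$. We reach a point $(n',x')$ with
$Am\le n-n'\le(A+d+3)m$ and $|x'-n'v|_1\le2(d+2)m$. Since $|v|_1<1$, we can fix
$A$ so large that $[nv]-x'\in L_{n-n'}$. Superadditivity then yields
\[
a_n([nv])\ge j\hat a_m(mv)-Cm\ge ng(v)-Cn^{2/3}\ln n.
\]
On the other hand $a_n([nv])\le ng(v)+C$, because $g$ is locally Lipschitz. We
conclude with the variance bound in \eqref{eq:conc}.
\qed

\subsection{Regular directions}

If $g$ is differentiable at $v$, we subtract its tangent plane and set
\[
Y_{s,t}(x,y)=\ln Z_{s,t}(x,y)-(t-s)g(v)-\nabla g(v)\cdot\big(y-x-(t-s)v\big),
\]
and $Y_n(x)=Y_{0,n}(0,x)$. The subtracted term is additive, so
$Y_{r,t}(x,z)\ge Y_{r,s}(x,y)+Y_{s,t}(y,z)$. The concavity of $g$ gives
$QY_n(x)\le0$, hence
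\begin{equation}\label{eq:neg}
Q|Y_n(x)|\le2\,Q[Y_n(x)_-].
\end{equation}
We say that $v$ is \emph{regular} if $g$ is differentiable at $v$ and, for every
$q>\chi(v)$, there is $C$ such that for all large $k$
\begin{equation}\label{eq:reg}
Q|Y_k(x)|\le C\Big(k^q+\frac{|x-kv|^2}k\Big)
\qquad\text{if }x\in L_k,\ |x-kv|\le k^{9/10}.
\end{equation}

\begin{lemma}\label{lem:reg}
Almost every direction is regular.
\end{lemma}

\proof
For a rational $q>0$ and an integer $N$, let $A_{q,N}$ be the Borel set of
directions $v'$ such that
\[
Q|\ln Z_j([jv'])-jg(v')|\le j^q\qquad\text{for all }j\ge N.
\]
By Lebesgue's theorem, almost every $v$ is a density point of each $A_{q,N}$
which contains it. By Alexandrov's theorem, a concave function has a second order
expansion almost everywhere. So, for almost every $v$ and all $v'$ near $v$,
\[
g(v')\ge g(v)+\nabla g(v)\cdot(v'-v)-C|v'-v|^2.
\]
Let $v$ have both properties. Take a rational $q>\chi(v)$, and $N$ such that
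$v\in A=A_{q,N}$. For $v'\in A$ near $v$ and $j\ge N$, we then have
\begin{equation}\label{eq:half}
Q[Y_j([jv'])_-]\le j^q+Cj|v'-v|^2+C.
\end{equation}

Let $x$ be as in \eqref{eq:reg}, and put $\rho=(1+|x-kv|)/k\le2k^{-1/10}$. Write
$k=2j+k_0$ with $k_0\in\{2d(d+1),2d(d+1)+1\}$. For $|z|\le\rho$, the points
$v_\pm=x/(2j)\pm z$ are within $C\rho$ of $v$. As $v$ is a density point of $A$,
for large $k$ we can choose $z$ so that both lie in $A$. Since $jv_++jv_-=x$, the
remainder $x-[jv_+]-[jv_-]$ belongs to $L_{k_0}$. We go from $0$ to $x$ by these
three displacements and apply \eqref{eq:half} twice. This gives
$Q[Y_k(x)_-]\le2k^q+Ck\rho^2+C$, and \eqref{eq:neg} ends the proof.
\qed

\section{The cost of a narrow tube}\label{s:tubes}

If a narrow tube had a fair chance of being almost optimal, the polymer could pick
the best of many parallel tubes, and its free energy would be too close to
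$ng(v)$. So narrow tubes are costly, and the costs of successive blocks add up.

\begin{proposition}\label{prop:tube}
Let $v$ be regular, with $\chi=\chi(v)>0$. Then \eqref{eq:exit} holds for every
$\zeta<(1+\chi)/2$.
\end{proposition}

\proof
We may assume $\zeta>0$. Fix $\varepsilon\in(0,1/10)$ such that
\begin{equation}\label{eq:eps}
2(1+\varepsilon)\zeta-1+5\varepsilon<\chi.
\end{equation}
By the definition of $\chi$, we can let $N\to\infty$ along a sequence for which
\[
S:=Q|Y_N([Nv])|=N^{\chi+o(1)}.
\]
Set
\[
k=\lfloor N^{1-\varepsilon}\rfloor,\quad m=N-2k,\quad
J=\lfloor N^\varepsilon\rfloor,\quad n=Jm,\quad r=2n^\zeta.
\]
From $\chi>0$, \eqref{eq:eps} and lemma \ref{lem:rate} we get, for $q>\chi$ close
enough to $\chi$,
\begin{equation}\label{eq:small}
k^q+\frac{(J^2r)^2}k=o(S),\qquad J^2r=o(k^{9/10}).
\end{equation}

For $z\in L_s$, consider the tube
$\{(t,y):s\le t\le s+m,\ |y-z-(t-s)v|\le r\}$. Let $B(s,z)$ be the maximum of
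$Y_{s,s+m}(x,y)$, computed with only the paths which stay in this tube, over all
$y$ and all $x$ with the same parity as $z$. The law of $B=B(s,z)$ does not depend
on $(s,z)$. Since $|v|_1<1$, some deterministic path stays within bounded distance
of the axis of the tube. Keeping only this path shows that $Q[B_-^2]\le CN^2$.

\smallskip
\emph{Step 1: one block.} We claim that, for large $N$,
\begin{equation}\label{eq:block}
\pi:=Q(B\ge-S/4)\le\frac{2\ln N}{J^2}.
\end{equation}
Let $e_1$ be the first basis vector, and $z_i=[kv]+4i\lceil r\rceil e_1$ for
$1\le i\le J^2$. The tubes based at the points $(k,z_i)$ are disjoint, so the
variables $B(k,z_i)$ are independent. Let $B^*$ be their maximum, and let $(x,y)$
be endpoints which achieve it. Then
\[
Y_N([Nv])\ge Y_{0,k}(0,x)+B^*+Y_{N-k,N}(y,[Nv]).
\]
The pair $(x,y)$ depends only on the slices in $(k,N-k]$. Both $x$ and $[Nv]-y$
have the parity of $k$ and are within $CJ^2r$ of $kv$, so they belong to $L_k$.
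We condition on these slices and use \eqref{eq:reg} and \eqref{eq:small}: the two
outer terms are $o(S)$ in $L^1(Q)$. By \eqref{eq:neg} and the Cauchy--Schwarz
inequality,
\[
S\le2Q[B^*_-]+o(S)\le\frac S2+CN\,Q(B^*<-S/4)^{1/2}+o(S).
\]
As $S\to\infty$, it follows that $(1-\pi)^{J^2}=Q(B^*<-S/4)\ge N^{-2}$ for large
$N$. This proves \eqref{eq:block}.

\smallskip
\emph{Step 2: $J$ blocks in a row.} A path in $T_n(v,\zeta)$ stays in the tubes
based at $(im,[imv])$, $0\le i<J$. By \eqref{eq:block}, with probability at least
$1-2(\ln N)/J$, the $J$ variables $B(im,[imv])$ are all smaller than $-S/4$. On
this event, summing over the positions at times $m,2m,\dots,Jm$ gives
\begin{equation}\label{eq:final}
\mu_{n,[nv]}(T_n(v,\zeta))\le(2n+1)^{dJ}\exp\big(-JS/4-Y_n([nv])\big).
\end{equation}
We have $\ln n=o(S)$. Since $\chi<1$, we also have
\[
Q|Y_n([nv])|\le N^{(1+\varepsilon)\chi+o(1)}=o(JS).
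\]
Hence the right-hand side of \eqref{eq:final} tends to $0$ in probability.
\qed

\begin{rem}
Give each step $e$ of the walk a weight proportional to $e^{-\nabla g(v)\cdot e}$,
and leave the endpoint free. The endpoint $x$ then has weight proportional to
$e^{Y_n(x)}$. So \eqref{eq:final} and \eqref{eq:exit} hold for this polymer as
well.
\end{rem}

\section{Growth of the fluctuations}\label{s:fluct}

Write $\eta(t,y)=F(u(t,y))$, with $F$ non-decreasing and the $u(t,y)$ i.i.d.\
uniform on $(0,1)$. From now on, slices and $\G_t$ refer to the variables $u$. Fix
$n$ and $x\in L_n$, let $\mu=\mu_{n,x}$, and let
\[
\PP(du,d\omega)=Q(du)\,\mu(d\omega)
\]
be the joint law of the environment and the path, with expectation $\EE$.

To \emph{raise} a site means to replace its variable $u$ by $(1+u)/2$. This
increases $\eta(t,y)$ by an amount $\Delta(t,y)\ge0$, and $Q(\Delta>0)>0$ since
$F$ is not constant. Let $\sigma_t$ be the map on pairs $(u,\omega)$ which raises
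$(t,\omega_t)$ and keeps $\omega$. For a function $\Phi(u,\omega)$, put
\[
\nabla_t\Phi=\Phi\circ\sigma_t-\Phi.
\]
We call $\Phi$ \emph{monotone on} a set $I$ of times if $\nabla_t\Phi\ge0$ for all
$t\in I$.

For a fixed path $\omega$, the map $\sigma_t$ does not decrease $\mu(\omega)$, and
it sends $Q$ to a measure bounded by $2Q$. Therefore
\begin{equation}\label{eq:cost}
\EE[G\circ\sigma_t]\le2\,\EE[G]\qquad\text{for all }G\ge0.
\end{equation}

We show that a raise has a polynomially small effect on any bounded monotone
function, while at strong disorder its effect on $\ln Z_n(x)$ is of order one.

\subsection{Monotone functions}

In this subsection, constants do not depend on $\beta$, $F$ or $x$.

\begin{proposition}\label{prop:infl}
For every $\delta>0$ there is $\alpha=\alpha(d,\delta)>0$ with the following
property. For $n\ge n_0(d,\delta)$, there is a random time
$\tau\in\{1,\dots,n\}$, independent of $(u,\omega)$ and taking each value with
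probability at most $5/n$, such that
\[
\PP(\nabla_\tau\Phi>n^{-\alpha})\le\delta
\]
for every $\Phi$ which is monotone on $\{1,\dots,n\}$ and satisfies $|\Phi|\le1$.
\end{proposition}

The idea is as follows. Given a function which is monotone on a time window, we
build a bounded function which responds to raises in the first quarter of the
window and ignores raises in the last quarter. We add a small multiple of it if
$\tau$ is in the first quarter, and subtract it if $\tau$ is in the last. This
amplifies $\nabla_\tau$ at first order and changes the $L^2$ norm only at second
order. We then repeat the operation in the quarter which contains $\tau$.

We first treat one window. Take times $t_i=t_0+im$, $0\le i\le4$, with $t_0\ge1$
and $t_4+m\le n$. The window is $(t_1,t_4+m]$. Put
\[
X_i=\omega_{t_i},\qquad \D=\sigma(\G_{t_4},\omega_1,\dots,\omega_{t_3}).
\]
Expressions such as $\mu(X_0|X_1)$ or $\PP(X_0|\G_t)$ denote conditional
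probabilities evaluated at the values actually taken. Two facts are used
repeatedly: $\omega$ is a Markov chain under $\mu$, and the law of
$(\omega_r)_{r<s}$ given $\omega_s$ depends only on the slices before $s$. Define
\begin{gather*}
i_1=\ln\frac{\PP(X_0|\G_{t_4})}{\PP(X_0|\G_{t_1})},\qquad
i_2=\ln\frac{\mu(X_0|X_1)}{\mu(X_0|X_3)},\qquad
i_3=\ln\frac{\mu(X_3|X_2)}{\PP(X_3|X_0,\G_{t_4})},\\
R=e^{i_1+i_2-i_3}\ \min_{0\le s\le t_2}\frac{\mu(X_3|\omega_s)}{\mu(X_3)}.
\end{gather*}

\begin{lemma}\label{lem:window}
Let $\psi$ take values in $[0,1]$ and be monotone on $(t_1,t_2]$. Let
$U=\EE[R\psi|\D]$. Then:
\begin{enumerate}
\item[(a)] $\nabla_tU=0$ for $t>t_4$;
\item[(b)] $\nabla_tU\ge\EE[R\,\nabla_t\psi|\D]$ for $t\in(t_1,t_2]$;
\item[(c)] for $M\ge2$,
$\ \PP(R<1/M\text{ or }U>M)\le C\big(1+\EE[i_1+i_2+i_3]\big)/\ln M$.
\end{enumerate}
\end{lemma}

\proof
Given $\D$, the slices after $t_4$ and the path after $t_3$ have the law
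\[
Q(du_{>t_4})\,\frac{\mu(X_3)}{\PP(X_3|\G_{t_4})}\,\mu(\omega_{>t_3}|X_3).
\]
Bayes' rule gives
\[
\PP(X_0|\G_{t_4})\,\PP(X_3|X_0,\G_{t_4})=\PP(X_3|\G_{t_4})\,\mu(X_0|X_3).
\]
Hence
\begin{equation}\label{eq:U}
U=\frac{\mu(X_0|X_1)}{\PP(X_0|\G_{t_1})}\int Q(du_{>t_4})
\sum_{\omega_{>t_3}}\frac{\mu(\omega_{>t_3}|X_3)}{\mu(X_3|X_2)}\,
\Big(\min_{s\le t_2}\mu(X_3|\omega_s)\Big)\,\psi .
\end{equation}
This shows (a).

Now raise $(t,\omega_t)$ with $t\in(t_1,t_2]$. The first fraction in \eqref{eq:U}
involves only slices up to $t_1$, and the second only slices after $t_2$, so
neither changes. For $s\ge t$, $\mu(X_3|\omega_s)$ does not change either. For
$s<t$, recall that the raise multiplies the weights of all paths through
$(t,\omega_t)$ by the same factor, which is at least $1$. By the Markov property,
the new value of $\mu(X_3|\omega_s)$ is then a convex combination of the old
values of $\mu(X_3|\omega_s)$ and $\mu(X_3|\omega_t)$. So the minimum in
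\eqref{eq:U} does not decrease. Since $\psi\ge0$, (b) follows.

For (c), we first note that $\EE[e^{-i_l}]\le1$ for $l=1,2,3$. Indeed, condition
respectively on $\G_{t_4}$, on $(\G_n,X_1,X_3)$ and on $(\G_n,X_0,X_2)$. The
numerator in $i_l$ is then the conditional law of the remaining variable, and the
denominator is another probability. It follows that $\EE|i_l|\le\EE[i_l]+2$.

Next, under $\mu(\,\cdot\,|X_3)$, the process
$s\mapsto\mu(X_3)/\mu(X_3|\omega_s)$ is a non-negative supermartingale started
from $1$. By the maximal inequality, the minimum in the definition of $R$ is below
$M^{-1/2}$ with probability at most $M^{-1/2}$. This minimum is at most $1$, and
$i_1,i_2$ are $\D$-measurable, so
\[
U\le e^{i_1+i_2}\,\EE[e^{-i_3}|\D].
\]
Now (c) follows from Markov's inequality, applied to the events
$\sum_l|i_l|>\frac12\ln M$ and $\EE[e^{-i_3}|\D]>M^{1/2}$.
\qed

\medskip
We now choose nested windows at random, independently of $(u,\omega)$. Let
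$J=\lfloor\log_4n\rfloor-1$. Let $b$ be uniform among the integers of $[n/4,n/2]$,
and let $I_0$ be the integer interval $(b,b+4^J]$. For $j<J$, let $I_{j+1}$ be a
uniformly chosen quarter of $I_j$. Define $\tau$ by $I_J=\{\tau\}$. The objects
above, built on the window $I_j$, carry an index $j$. Conditional expectations
given $\D_j$ are always taken with the windows frozen. Otherwise $\PP$ and $\EE$
include the choice of the windows.

\begin{lemma}\label{lem:entropy}
For large $n$,
$\ \sum_{j<J}\EE[i_{1,j}+i_{2,j}+i_{3,j}]\le20\,d\ln(2n+1)$.
\end{lemma}

\proof
Let $\mathsf H$ and $\mathsf I$ denote conditional entropy and mutual information
under $\PP$. Put
\begin{align*}
A_t(l)&=\mathsf H(\omega_t|\G_{t+l}),&
B^\pm_t(l)&=\mathsf H(\omega_t|\omega_{t\pm l},\G_n),&
K_t(l)&=\mathsf I(\omega_{t-l};\G_n|\G_t).
\end{align*}
These numbers lie in $[0,d\ln(2n+1)]$. As functions of $l$, $A_t$ and $K_t$ are
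non-increasing and $B_t^\pm$ are non-decreasing. This follows from the data
processing inequality and the two facts recalled above.

For a fixed window,
\begin{align*}
\EE[i_1]&=A_{t_0}(m)-A_{t_0}(4m),\\
\EE[i_2]&=B^+_{t_0}(3m)-B^+_{t_0}(m),\\
\EE[i_3]&=B^-_{t_3}(3m)-B^-_{t_3}(m)+\mathsf I(X_3;\G_n|X_0,\G_{t_4}).
\end{align*}
Given $X_3$ and $\G_{t_4}$, the variable $X_0$ is independent of $\G_n$. By the
chain rule, the last term therefore equals $K_{t_4}(m)-K_{t_4}(4m)$.

For a fixed $t$, the increments of any one of these four monotone functions over
the intervals $[m,3m]$ or $[m,4m]$, $m=1,4,16,\dots$, have total size at most
$d\ln(2n+1)$. At each scale, each of $t_0,t_3,t_4$ is the sum of $b$ and an
independent variable, so it takes any given value with probability at most $5/n$.
It remains to sum over $t\le n$.
\qed

\medskip
\noindent{\it Proof of proposition \ref{prop:infl}.}
Let $\varphi(z)=e^z/(1+e^z)$, and let $\kappa\in(0,1)$ be chosen later. Let
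$s_j=1$ if $I_{j+1}$ is the first quarter of $I_j$, $s_j=-1$ if it is the last,
and $s_j=0$ otherwise. Define $\Phi_0=\Phi$ and
\[
U_j=\EE[R_j\,\varphi(\Phi_j)|\D_j],\qquad
\Phi_{j+1}=(1-\kappa^2)\Phi_j+\kappa s_j\frac{U_j}{1+U_j}.
\]
By induction and lemma \ref{lem:window} (a) and (b), $\Phi_j$ is monotone on
$I_j$, and $D_j=\nabla_\tau\Phi_j$ satisfies
\begin{equation}\label{eq:always}
D_{j+1}\ge(1-\kappa^2)D_j\ge0.
\end{equation}
The sign $s_j$ is centered and independent of $(\Phi_j,U_j)$. Hence
$\EE[\Phi_{j+1}^2]\le(1-\kappa^2)\EE[\Phi_j^2]+\kappa^2$. With \eqref{eq:cost},
this gives for all $j$
\begin{equation}\label{eq:bounded}
\EE[\Phi_j^2]\le1,\qquad \EE[D_j]\le3.
\end{equation}

Given $M\ge2$, call the step $j$ \emph{good} if
\begin{gather*}
|\Phi_j|\le M,\qquad D_j\le M,\qquad R_j\ge1/M,\qquad U_j\le M,\\
R_j\nabla_\tau\varphi(\Phi_j)\le M\,\EE[R_j\nabla_\tau\varphi(\Phi_j)|\D_j].
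\end{gather*}
The last condition fails with probability at most $1/M$, by the conditional Markov
inequality. By \eqref{eq:bounded}, lemma \ref{lem:window} (c) and lemma
\ref{lem:entropy}, the expected number of steps which are not good is at most
$CJ/\ln M$, where $C$ depends only on $d$. The $s_j$ are i.i.d.\ and equal $1$
with probability $1/4$. So we can fix $M=M(d,\delta)$, independent of $\kappa$,
such that for large $n$ the following event has probability at least $1-\delta$:
\begin{equation}\label{eq:event}
D_J\le M,\quad\text{and at least $J/8$ steps are good and have $s_j=1$.}
\end{equation}

At a good step with $s_j=1$, we have
$\nabla_\tau\varphi(\Phi_j)\ge\varphi'(2M)D_j$. Lemma \ref{lem:window} (b) then
gives $\nabla_\tau U_j\ge M^{-2}\varphi'(2M)D_j$. This lower bound is at most $1$,
and $U_j\le M$. Hence
\[
D_{j+1}\ge(1-\kappa^2+c_M\kappa)D_j,\qquad c_M=\frac{\varphi'(2M)}{M^2(M+2)^2}.
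\]
Using \eqref{eq:always} at the other steps, we find that on the event
\eqref{eq:event}
\[
M\ge D_J\ge\gamma^JD_0,\qquad \gamma=(1-\kappa^2)(1+c_M\kappa)^{1/8}.
\]
Choose $\kappa$ so small that $\gamma>1$. Then
$\nabla_\tau\Phi=D_0\le n^{-\alpha}$ on this event for large $n$, with
$\alpha=\frac12\log_4\gamma$.
\qed

\subsection{The effect of a raise at strong disorder}

The next lemma is the only place where strong disorder is used. Its proof
translates a part of the environment and applies Jensen's inequality, in the
spirit of \cite{Ju}.

\begin{lemma}\label{lem:loc}
Assume $p(\beta,v)<0$. There are $c_0>0$ and pairs $(n,x)$, with $n$ arbitrarily
large, $x\in L_n$ and $|x-nv|\le\sqrt n\ln n$, such that
\[
\PP\big(\nabla_t\ln Z_n(x)\ge c_0\big)\ge c_0\qquad\text{for all }1\le t\le n.
\]
\end{lemma}

\proof
Write $p=p(\beta,v)$ and $b_n(x)=Q\ln W_n(x)$, with $b_0=0$. Decompose
$\widetilde W_t$ in \eqref{eq:slice} according to the step
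$e=\omega_t-\omega_{t-1}$. Delete this step and the slice $t$, and translate the
later slices by $-e$. We obtain
\[
\widetilde W_t=\sum_eP(\omega_t-\omega_{t-1}=e\,|\,\omega_n=x)\,W^{(e)},
\]
where $W^{(e)}$ has the law of $W_{n-1}(x-e)$. The steps of the bridge are
exchangeable, so the coefficients do not depend on $t$. By the concavity of the
logarithm, for every $t\le n$,
\begin{equation}\label{eq:insert}
Q\ln V_t\le\delta_n(x):=b_n(x)-P[b_{n-1}(\omega_{n-1})\,|\,\omega_n=x].
\end{equation}
In particular $\delta_n(x)\ge-C$, by \eqref{eq:V}. Along a long bridge these
increments telescope:
\[
\sum_{n=1}^NP\big[\delta_n(\omega_n)\,\big|\,\omega_N=[Nv]\big]
=b_N([Nv])=Np+o(N).
\]
Under this bridge, $\omega_n$ has mean $nv+O(1)$ and variance at most $n$, by
exchangeability. So the terms with $n\le\sqrt N$ or $|\omega_n-nv|>\sqrt n\ln n$
contribute at least $-o(N)$. For large $N$, there is therefore a pair $(n,x)$ with
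$n>\sqrt N$, $|x-nv|\le\sqrt n\ln n$ and $\delta_n(x)\le p/2$.

Fix such a pair and $t\le n$. By \eqref{eq:insert}, the Cauchy--Schwarz inequality
and \eqref{eq:V},
\[
\frac{|p|}2\le Q\Big[\frac{1-V_t}{V_t}\Big]\le C\,Q[(1-V_t)^2]^{1/2}
\le C\Big(Q\sum_yf_t(y)^2\Big)^{1/2}.
\]
Let $w_y^+$ be the raised value of $w_y$, and let
\[
\Gamma=\sum_yf_t(y)^2\,w_y\min(1,w_y^+-w_y).
\]
Since $f_t$ is independent of the slice $t$, we get $Q\Gamma\ge c$. On
$\{\omega_t=y\}$, the raise multiplies $Z_n(x)$ by $1+f_t(y)(w_y^+-w_y)/V_t$.
Hence, by \eqref{eq:slice},
\[
\EE\min\big(1,e^{\nabla_t\ln Z_n(x)}-1\big)\ge Q\Big[\frac\Gamma{(1+V_t)^2}\Big].
\]
As $\Gamma\le V_t$, we have $Q[\Gamma1_{V_t>A}]\le C/A$ for all $A>0$. Taking $A$
large, we see that the right-hand side is bounded below by a positive constant.
The lemma follows.
\qed

\section{Superdiffusivity}

\noindent{\it Proof of theorem \ref{th:main}.}
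By lemma \ref{lem:reg} and proposition \ref{prop:tube}, it is enough to show that
$\chi(v)>0$ when $v$ is regular and $p(\beta,v)<0$. Take $(n,x)$ from lemma
\ref{lem:loc}, and put
\[
S=1+Q|Y_n(x)|,\qquad \Phi=\tanh(Y_n(x)/S).
\]
The function $\Phi$ is monotone and $|\Phi|\le1$. With probability at least
$c_0/2$, we have both $\nabla_\tau Y_n(x)\ge c_0$ and $|Y_n(x)|\le2S/c_0$. In that
case $\nabla_\tau\Phi\ge c/S$. Proposition \ref{prop:infl} with $\delta=c_0/4$
then forces $S\ge cn^\alpha$.

On the other hand, \eqref{eq:reg} gives $S\le C(n^q+\ln^2n)$ for every
$q>\chi(v)$. Since $n$ is arbitrarily large, $\chi(v)\ge\alpha>0$.
\qed

\medskip
\noindent{\it Proof of theorem \ref{th:one}.}
We combine proposition \ref{prop:tube} with the inequality $\chi\ge(1-\xi)/2$ of
Newman and Piza \cite{NP,Pi}, which we check for our definitions. Let $v$ be
regular, and suppose that $\xi(v)<\zeta<3/5$. Fix $q$ with $1/5<q<(1-\zeta)/2$,
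and put $\rho=n^{q-1}$.

Raise each site of the tube $\{(t,y):1\le t\le n,\ |y-tv|\le n^\zeta\}$
independently with probability $\rho$. This turns $Y=Y_n([nv])$ into a variable
$Y'$. Each $u(t,y)$ in the tube now has a density with values $1\pm\rho$. So the
density of the new environment has second moment at most
$(1+\rho^2)^{Cn^{1+\zeta}}$, which tends to $1$. Hence the total variation
distance between the laws of $Y$ and $Y'$ tends to $0$.

By \eqref{eq:slice},
\[
\EE\min(1,\Delta(t,\omega_t))
=Q\Big[V_t^{-1}\sum_yf_t(y)w_y\min(1,\Delta(t,y))\Big].
\]
The sum has a fixed positive mean and is at most $V_t$. As at the end of the proof
of lemma \ref{lem:loc}, the expectation is therefore bounded below. Let
\[
\Gamma=\sum\mu(\omega_t=y)\min(1,\Delta(t,y))\le n,
\]
the sum being over the tube. Since $\zeta>\xi(v)$, the path stays in the tube with
probability tending to $1$. So $Q\Gamma\ge2cn$ for some $c>0$ and large $n$, and
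$Q(\Gamma\ge cn)\ge c$.

By Jensen's inequality, $(Y'-Y)/\beta$ is at least the part of $\Gamma$ which comes
from the raised sites. Given $u$, this part has mean $\rho\Gamma$ and variance at
most $\rho\Gamma$. Hence, for some $c'>0$ and large $n$, $Y'-Y\ge c'n^q$ with
probability at least $c'$.

If we had $\chi(v)<q$, both $Y/n^q$ and $Y'/n^q$ would tend to $0$ in probability,
which is impossible. So $\chi(v)\ge q>1/5$. Proposition \ref{prop:tube} now gives
$\xi(v)>3/5$, a contradiction.
\qed

\medskip
\noindent{\it Proof of theorem \ref{th:lpp}.}
The maximizer is almost surely unique because the law is atomless. In
\eqref{eq:markov}, the sum becomes a maximum. The facts about $g$ recalled in
section \ref{s:prel} remain true (cf.\ \cite{Ma}). We go through the other changes.

\emph{Sections \ref{s:prel} and \ref{s:tubes}.} Let
$\eta^*_t=\max_{y\in L_t}|\eta(t,y)|$. The $t$-th martingale difference is bounded
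by $\eta^*_t+Q\eta^*_t$. Since $Qe^{\eta^*_t}\le Cn^d$, Jensen's inequality gives
$Qe^{\eta^*_t/\ln n}\le C$. So \eqref{eq:conc} holds for $\theta\le1/(2\ln n)$,
with $C\ln^2n$ in place of $C$. This changes only the logarithms in the proof of
lemma \ref{lem:rate}. The proofs of lemma \ref{lem:reg} and of \eqref{eq:block}
are unchanged. In place of \eqref{eq:final}, we note that on the event considered
there, the maximizer can belong to $T_n(v,\zeta)$ only if $Y_n([nv])\le-JS/4$.
This has vanishing probability, so proposition \ref{prop:tube} holds.

\emph{Proposition \ref{prop:infl}.} A raise on the maximizer does not change the
maximizer, so \eqref{eq:cost} holds. In particular, it suffices to define all
functions $\PP$-almost everywhere. We now have $i_2=0$ and $R=e^{i_1-i_3}$, and
\eqref{eq:U} reads
\[
U=\frac1{\PP(X_0|\G_{t_1})}\int Q(du_{>t_4})\,
1_{\{\text{the maximizer visits }(t_3,X_3)\}}\,\psi.
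\]
A maximizer which visits $(t_3,X_3)$ agrees with $\omega$ up to time $t_3$. So the
indicator does not decrease when $(t,\omega_t)$ is raised, for $t\in(t_1,t_2]$.
This gives lemma \ref{lem:window} (b). The rest of the proof is unchanged.

\emph{Lemma \ref{lem:loc}.} We take $x=[nv]$, and we have
$\nabla_tY_n(x)=\Delta(t,\omega_t)$. The function $F$ is strictly increasing, so
$Q(\Delta<c_0)\to0$ as $c_0\to0$. The probability that some path has $n/20$ or
more sites with $\Delta<c_0$ is at most $(4d)^nQ(\Delta<c_0)^{n/20}$. This tends
to $0$ if $c_0$ is small. Since $\tau$ takes each value with probability at most
$5/n$,
\[
\PP(\nabla_\tau Y_n(x)\ge c_0)\ge3/4-o(1).
\]
With $S=1+Q|Y_n(x)|$, we also have $|Y_n(x)|\le4S$ with probability at least
$3/4$. The proof of theorem \ref{th:main} therefore applies with $\delta=1/4$. It
gives $\chi(v)\ge\alpha(d,1/4)$ for every regular $v$, and we can take
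$\kappa_d=\alpha(d,1/4)/2$.
\qed

\end{document}
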